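\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nonvanishing of modular $L$-functions twisted by characters of $4$-full conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of even weight and trivial character. By a theorem of Rohrlich, $L(\half,f\otimes\chi)\neq 0$ for all but finitely many Dirichlet characters $\chi$ ramified within a fixed finite set of primes. We allow the ramified primes to vary, and prove nonvanishing whenever the conductor $q$ of $\chi$ satisfies $q\gg \rad(q)^{11/3+\epsilon}$. Consequently only finitely many twists of $4$-full conductor vanish, and for all large $p$ an elliptic curve over $\Q$ gains no rank above the second layer of the cyclotomic $\Z_p$-extension.
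\end{abstract}

\maketitle

\section{Introduction}

The growth of the rank of an elliptic curve $E/\Q$ in abelian extensions is governed by the central values of its twisted $L$-functions. If $\chi$ is a character of an abelian field $K$ and $L(E,\chi,1)\ne0$, then the $\chi$-part of $E(K)$ is finite, by a theorem of Kato \cite[Corollary 14.3]{kat}. The basic nonvanishing result is that of Rohrlich \cite{roh,roh2}. It states that among the characters unramified outside a fixed finite set of primes, only finitely many have $L(E,\chi,1)=0$.

It should not be necessary to fix the primes. Extending predictions of David, Fearnley and Kisilevsky \cite{dfk}, Mazur and Rubin \cite{mazrub} conjecture that
\begin{align}
\label{conj} L(E,\chi,1)\neq 0
\end{align}
for all but finitely many even primitive characters $\chi$ whose order $D$ satisfies $\phi(D)>4$. The analytic approach to (\ref{conj}) rests on the fact that if one twist vanishes, then so do its Galois conjugates. One therefore tries to show that the average over the conjugates is nonzero. Let $q$ be the conductor of $\chi$ and let $R=\rad(q)$ be the product of the primes dividing $q$. The number of conjugates can be as small as about $q/R$. In Rohrlich's setting this is a positive proportion of all characters mod $q$, but once $R$ is a power of $q$ the average is a thin one.

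Chinta \cite{chi} treated such thin averages by inserting a mollifier. For large $q$ which are powers of an odd prime of good reduction, he obtained (\ref{conj}) when $D>q^{7/8+\epsilon}$. This covers all characters of conductor $p^n$ for $n\ge 9$ and $p$ large. For prime conductors, the exponent $\frac78$ has been lowered to $\frac{45}{52}$ by Dasgupta and Khan \cite{daskha}.

In this paper the conductor may have any number of prime factors, and these may divide the level. We normalize $L$-functions so that the central point is $\half$. Our result is the following.

\begin{theorem}
\label{main} Let $f$ be a holomorphic newform of even weight, level $N$ and trivial character, and let $\epsilon>0$. There is a constant $C$, depending on $f$ and $\epsilon$, such that $L(\half,f\otimes\chi)\ne 0$ for every primitive character $\chi$ whose conductor $q$ satisfies
\begin{align*}
q\ge C\rad(q)^{\frac{11}{3}+\epsilon}.
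\end{align*}
If $f$ is attached to an elliptic curve and $(q,N)=1$, then one may take $C=C_0N^{1+\epsilon}$, with $C_0$ depending only on $\epsilon$.
\end{theorem}

\noindent Recall that $q$ is $4$-full if $p\mid q$ implies $p^4\mid q$. For such $q$ we have $\rad(q)\le q^{1/4}$, so Theorem \ref{main} proves the conjecture of Mazur and Rubin for the characters of $4$-full conductor. Together with Kato's theorem, it also shows that an elliptic curve of conductor $N$ satisfies
\begin{align*}
\operatorname{rank} E(\Q(\mu_{p^\infty}))=\operatorname{rank} E(\Q(\mu_{p^3}))
\end{align*}
for every prime $p\gg_\epsilon N^{3+\epsilon}$. In particular, for these $p$ the rank in the cyclotomic $\Z_p$-extension is attained at the second layer. We do not prove the full conjecture. Our argument gives nothing for the conductors $p^2$ and $p^3$, which correspond to the first two layers.

We use Rohrlich's averaging and Chinta's mollifier. The mollifier can be kept very short, because the kernel of $\chi$ contains few small integers. What remains is the average of the root numbers, which is a sum of Kloosterman sums. Weil's bound for these would give Theorem \ref{main} with $4$ in place of $\frac{11}{3}$, and this just misses the $4$-full conductors. The further saving comes from the next estimate.

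\begin{theorem}
\label{main2} Let $q\ge1$ be an integer, $R=\rad(q)$, $(ab,q)=1$ and $M\ge 1$. Then for any $\epsilon>0$ we have
\begin{align}
\label{main2line} \sum_{\substack{1\le m\le M\\ (m,q)=1}} S(m,a;q)S(m,b;q)\ll q^{1+\epsilon}\Big( \frac{M(a-b,q)}{q}+M^{\frac23}R^{\frac13}+M^{\half}\Big(\frac qR\Big)^{\frac14}\Big),
\end{align}
where $S(m,a;q)$ is the Kloosterman sum. The implied constant depends only on $\epsilon$.
\end{theorem}

\noindent Estimates of this type are due to Blomer and Mili\'cevi\'c \cite{blomil}. We prove the variant that we need in full, by the same means: the evaluation of Kloosterman sums to prime power moduli, and Heath-Brown's $q$-analogue of van der Corput's method \cite{hea}. Khan \cite{kha} also combined this evaluation with differencing, to bound very short sums of single Kloosterman sums. We will apply Theorem \ref{main2} with $M$ a little larger than $R^2$.

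Throughout, $e(x)=\exp(2\pi i x)$ and $\tau$ is the divisor function. In the proofs, $\epsilon$ is an arbitrarily small positive number which may change from line to line.

\section{Proof of Theorem \ref{main2}}

Put $r=32R$. We may assume that $M\ge r$, since otherwise Weil's bound gives (\ref{main2line}). Write $q=q_1q_2$, where $q_2$ is the product of those $p^n\| q$ for which $p$ is odd and $n\ge2$, or $p=2$ and $n\ge 6$. Then $q_1\mid r$. By twisted multiplicativity,
\begin{align*}
S(m,a;q)=\prod_{p^n\|q}S(m,a_p;p^n),\qquad a_p\equiv a\,\overline{(q/p^n)}^{\,2} \bmod p^n,
\end{align*}
where the bar denotes the multiplicative inverse. Define $b_p$ in the same way, and note that $(a_p-b_p,p^n)=(a-b,p^n)$.

Let $p^n\|q_2$ and $p\nmid m$. Then
\begin{align}
\label{eval} S(m,a_p;p^n)=p^{\frac n2}\sum_{\substack{u\in\Z_p^\times\\ u^2=ma_p}}\theta_p(u)\,e\Big(\frac{2u}{p^n}\Big).
\end{align}
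For odd $p$ this is \cite[(12.39)]{iwakow}, and $\theta_p(u)$ is $(\frac up)^n$ times a constant of modulus $1$. For $p=2$ it holds with a function $\theta_2(u)$ which is bounded by $3$ and depends only on $u\bmod 8$. To see this, let $h=\lfloor n/2\rfloor\ge3$. Replace the variable $x$ of the Kloosterman sum by $x(1+2^{n-h}z)$ and average over $z$. Only the $x$ with $mx^2\equiv a_2 \bmod 2^h$ survive, so the sum vanishes unless $ma_2=u^2$ for some $u\in\Z_2^\times$. In that case it equals $S(u,u;2^n)$, in which the surviving terms are those with $x\equiv\pm1\bmod 2^{h-1}$. This gives (\ref{eval}) with
\begin{align*}
\theta_2(u)=2^{-\frac n2}\sum_{\substack{x \bmod 2^n\\ x\equiv 1\bmod 2^{h-1}}}e\Big(\frac{u(x-1)^2\overline{x}}{2^n}\Big),
\end{align*}
which has the stated properties because $2h-2\ge n-3$.

By (\ref{eval}), the sum in (\ref{main2line}) is zero unless $b_p=a_pv_p^2$ with $v_p\in\Z_p^\times$ for every $p\mid q_2$. Assuming this, we have
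\begin{align*}
S(m,a_p;p^n)S(m,b_p;p^n)=p^n\sum_{\pm}\ \sum_{u^2=ma_p}\theta_p(u)\theta_p(\pm v_pu)\,e\Big(\frac{2(1\pm v_p)u}{p^n}\Big).
\end{align*}
Here $1\pm v_p$ divides $a_p-b_p$ in $\Z_p$, and for odd $p$ the factor $\theta_p(u)\theta_p(\pm v_pu)$ does not depend on $u$. Let $\OO=\prod_{p\mid q_2}\Z_p$, with its Haar probability measure. Multiplying over the primes, we find that the left hand side of (\ref{main2line}) is $q$ times a sum of $O(q^\epsilon)$ expressions of the form
\begin{align*}
T=\sum_{1\le m\le M}F_1(m)F_2(m),
\end{align*}
where
\begin{align*}
F_1(m)&=\frac{1_{(m,q_1)=1}}{q_1}\prod_{p^n\|q_1}S(m,a_p;p^n)S(m,b_p;p^n),\\
F_2(m)&=\sum_{\substack{u\in\OO^\times\\ u^2=\alpha m}}\vartheta(u)\,e\Big(\frac{cu}{q_2}\Big).
\end{align*}
In the last line $\alpha\in\OO^\times$, and $c\in\OO$ satisfies $(c,q_2)\le 2(a-b,q_2)$. The function $\vartheta$ is bounded. It is constant if $q_2$ is odd, and otherwise depends only on $u\bmod 8$. Both $F_1$ and $F_2$ are $O(q^\epsilon)$. Let
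\begin{align*}
Q=\frac{q_2}{(16Rc,q_2)}.
\end{align*}
We will prove the two bounds
\begin{align}
\label{first} T&\ll q^\epsilon\Big(\frac{M(a-b,q)}{q}+RQ\Big),\\
\label{second} T&\ll q^\epsilon\Big(\frac{M}{Q^{1/2}}+(MR)^{\half}+M^{\half}\Big(\frac qR\Big)^{\frac14}\Big).
\end{align}
These imply the theorem, since $\min\{RQ,MQ^{-1/2}\}$ and $(MR)^{1/2}$ are both at most $M^{2/3}R^{1/3}$.

We first record how a square root changes when $m$ is shifted by a multiple of $r$. For $s\in\Z$ put $t=8\alpha Rs$. Every prime $p\mid q_2$ divides $t$, so $w\mapsto w-t/w$ is an isometry of $\Z_p^\times$ onto itself. Hence it is a measure preserving bijection of $\OO^\times$. Given $u\in\OO^\times$, define $w$ and $u_s$ by
\begin{align}
\label{param} u=w-\frac tw,\qquad u_s=w+\frac tw.
\end{align}
Then
\begin{align}
\label{shift} u_s^2=u^2+\alpha rs,\qquad u_s-u=\frac{16\alpha Rs}{w}.
\end{align}
Thus $u_s$ is the unique square root of $u^2+\alpha rs$ which is congruent to $u$ modulo $8R\OO$. It follows that $(u_s)_{s'}=u_{s+s'}$ and $\vartheta(u_s)=\vartheta(u)$, and that $u\mapsto u_s$ maps the square roots of $\alpha m$ bijectively to those of $\alpha(m+rs)$.

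By (\ref{shift}), the function $F_1F_2$ has period $rQ$. So $T$ equals $M$ times the mean value of $F_1F_2$, up to an error $O(q^\epsilon RQ)$. This mean value is the product of the mean values of $F_1$ and $F_2$, since these have coprime periods. For $p\|q_1$, orthogonality gives
\begin{align*}
\frac1{p^2}\sum_{m=1}^{p-1}S(m,a_p;p)S(m,b_p;p)=\frac{pS(0,a_p-b_p;p)-1}{p^2}\ll\frac{(a-b,p)}{p}.
\end{align*}
The power of $2$ in $q_1$ is bounded, so the mean of $F_1$ is $O(q^\epsilon(a-b,q_1)/q_1)$. The mean of $F_2$ is
\begin{align*}
\kappa\int_{\OO^\times}\vartheta(u)\,e\Big(\frac{cu}{q_2}\Big)\,du\ll\frac{(c,q_2)}{q_2},
\end{align*}
where $\kappa\in\{\half,1\}$ is the Jacobian of $u\mapsto u^2$. Indeed, the factor of the integral at an odd prime is a normalized Ramanujan sum, and the factor at $2^n\|q_2$ vanishes unless $2^n\mid 8c$. This proves (\ref{first}).

We turn to (\ref{second}). Let $B=\lfloor M/r\rfloor$ and $I=[1,M]$. Replacing $m$ by $m+rs$ and averaging over $1\le s\le B$ gives
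\begin{align*}
T\ll\frac{q^\epsilon}{B}\sum_{|m|\le M}\ \sum_{\substack{u\in\OO^\times\\u^2=\alpha m}}\Big|\sum_{\substack{1\le s\le B\\ m+rs\in I}}e\Big(\frac{cu_s}{q_2}\Big)\Big|.
\end{align*}
We apply the Cauchy--Schwarz inequality and expand the square, to get
\begin{align}
\label{vdc} |T|^2\ll q^\epsilon\frac MB\sum_{|s|<B}\Big|\sum_{m\in I\cap(I-rs)}G_s(m)\Big|,
\end{align}
where
\begin{align*}
G_s(m)=\sum_{\substack{u\in\OO^\times\\u^2=\alpha m}}e\Big(\frac{c(u_s-u)}{q_2}\Big).
\end{align*}
By (\ref{shift}), the function $G_s$ has period $P=q_2/\rad(q_2)\le q/R$. By (\ref{param}), its Fourier coefficients are
\begin{align*}
\hat G_s(j)=\frac1P\sum_{m\bmod P}G_s(m)e\Big(\frac{-jm}{P}\Big)=\kappa\int_{\OO^\times}e\Big(\frac{16Rc\alpha sw^{-1}}{q_2}\Big)e\Big(\frac{-j\alpha^{-1}(w-t/w)^2}{P}\Big)\,dw.
\end{align*}
We claim that
\begin{align}
\label{coeffs} \hat G_s(0)\ll\frac{(s,Q)}{Q},\qquad \hat G_s(j)\ll q^\epsilon\Big(\frac{(j,P)}{P}\Big)^{\half}.
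\end{align}
The first bound holds because $\hat G_s(0)/\kappa$ is a product of normalized Ramanujan sums. For the second it is enough to show, for $A_1,A_2\in\Q_p$ and $t\in p\Z_p$, that
\begin{align}
\label{local} \int_{\Z_p^\times}e\Big(\frac{A_1}{w}+A_2\Big(w^2+\frac{t^2}{w^2}\Big)\Big)\,dw\ll\max\{1,|A_1|_p,|A_2|_p\}^{-\half}
\end{align}
with an absolute implied constant. Here $e$ is the standard character of $\Q_p/\Z_p$.

Let the maximum in (\ref{local}) be $p^\mu$. We may suppose that $\mu\ge1$. Write $A_i=B_i/p^\mu$, so that $B_1,B_2\in\Z_p$ and at least one of them is a unit. If $\mu=1$, then (\ref{local}) is Weil's bound \cite{wei} for the rational function $B_1/w+B_2w^2$. Suppose that $\mu\ge2$, and let $h=\lfloor\mu/2\rfloor$. Averaging over translations by $p^{\mu-h}\Z_p$ restricts the integral to the $w$ with
\begin{align}
\label{crit} 2B_2\Big(w^3-\frac{t^2}{w}\Big)\equiv B_1\bmod p^h.
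\end{align}
There are no solutions unless $B_2$ is a unit. If $p\le 3$, two solutions $w$ and $w'$ satisfy
\begin{align*}
2(w-w')\Big((w-w')^2+3ww'+\frac{t^2}{ww'}\Big)\equiv0\bmod p^h,
\end{align*}
and the last factor is not divisible by $p^2$. So the solutions have measure $O(p^{-h})=O(p^{-\mu/2})$. If $p\ge5$, the solutions of (\ref{crit}) form at most three classes mod $p^h$, by Hensel's lemma. This suffices for even $\mu$. For odd $\mu$, write $w=w_0+p^hz$ in each class. Modulo $\Z_p$ and up to a constant, the phase is $p^{-1}$ times a quadratic polynomial in $z$ with leading coefficient $3B_2$. The resulting Gauss sum saves a further factor $p^{1/2}$. This proves (\ref{local}), and with it (\ref{coeffs}).

Completing the sum over $m$ in (\ref{vdc}) and using (\ref{coeffs}), we obtain
\begin{align*}
\sum_{m\in I\cap(I-rs)}G_s(m)\ll M|\hat G_s(0)|+\sum_{0<|j|\le P/2}\frac{P}{|j|}|\hat G_s(j)|\ll q^\epsilon\Big(\frac{M(s,Q)}{Q}+P^\half\Big).
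\end{align*}
The term $s=0$ contributes $O(q^\epsilon MR)$ to (\ref{vdc}). Since $\sum_{1\le s<B}(s,Q)\le B\tau(Q)$, we conclude that
\begin{align*}
|T|^2\ll q^\epsilon\Big(MR+\frac{M^2}{Q}+MP^\half\Big).
\end{align*}
This is (\ref{second}), and the proof is complete.

\section{Proof of Theorem \ref{main}}

The next three lemmas reduce Theorem \ref{main} to a mean square estimate for an average of root numbers. We then deduce that estimate from Theorem \ref{main2}.

Let $g$ be a holomorphic newform of even weight $k$ and any character, with Hecke eigenvalues $\lambda_g(n)$ normalized so that $|\lambda_g(n)|\le\tau(n)$. Put $L(s,g\otimes\chi)=\sum_n\lambda_g(n)\chi(n)n^{-s}$, and let $\mathcal G(\chi)$ be the Gauss sum. We call the pair $(g,q)$ \emph{regular} if there are a positive integer $N_1$ coprime to $q$ and a number $\omega$ of modulus $1$ with the following property. For every primitive character $\chi \bmod q$, the entire function
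\begin{align*}
\Lambda(s,g\otimes\chi)=(N_1q^2)^{\frac s2}(2\pi)^{-s}\,\Gamma\Big(s+\frac{k-1}2\Big)L(s,g\otimes\chi)
\end{align*}
satisfies
\begin{align}
\label{fe} \Lambda(s,g\otimes\chi)=\omega\,\chi(N_1)\frac{\mathcal G(\chi)^2}{q}\,\Lambda(1-s,\overline g\otimes\overline\chi).
\end{align}
Let $F$ be the least positive integer such that $\Q(\mu_F)$ contains every abelian subfield of the Hecke field of $g$.

\begin{lemma}[Primes dividing the level]
\label{lem1} Theorem \ref{main} is a consequence of the following statement. Let $0<\eta<1$, let $(g,q)$ be regular, let $R=\rad(q)$, and suppose that
\begin{align}
\label{hyp} N_1R^{\frac{11}{3}}\le q^{1-\eta}.
\end{align}
If $q$ is large enough in terms of $\eta$, $k$ and $F$, then $L(\half,g\otimes\chi)\ne0$ for every primitive character $\chi\bmod q$.
\end{lemma}

\proof
If $(q,N)=1$, then $(f,q)$ is regular with $N_1=N$, by \cite[Proposition 14.20]{iwakow}. For an elliptic curve we have $k=2$ and $F=1$. Taking $\eta$ small in terms of $\epsilon$ gives the last assertion of Theorem \ref{main}.

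In general, let $\pi_p$ be the local component of $f$ at $p$. Its central character is trivial. By \cite[Proposition 3.8]{jaclan}, there is an integer $n_0$, depending on $f$, such that
\begin{align}
\label{stable} L(s,\pi_p\otimes\xi)=1,\qquad \varepsilon(s,\pi_p\otimes\xi)=\varepsilon(s,\xi)^2
\end{align}
whenever $p\mid N$ and $\xi$ is a character of $\Q_p^\times$ with conductor exponent greater than $n_0$. For $p\nmid N$ the representation $\pi_p$ is unramified, and (\ref{stable}) holds for every ramified $\xi$.

Write $\chi=\chi_0\chi_1$, where $\chi_0$ is the product of the components of $\chi$ at those $p\mid N$ which divide $q$ to a power at most $n_0$. Let $q'$ be the conductor of $\chi_1$, and let $g$ be the newform attached to $f\otimes\chi_0$. There are finitely many possibilities for $g$, and $q'\ge qN^{-n_0}$. The functions $L(s,f\otimes\chi)$ and $L(s,g\otimes\chi_1)$ differ by finitely many factors $(1-zp^{-s})^{\pm1}$ with $|z|\le1$, so they vanish at $\half$ together.

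It remains to check that $(g,q')$ is regular, with $N_1$ the largest divisor of the level of $g$ coprime to $q'$. Let $\psi$ be any primitive character mod $q'$. At a prime with $p^n\|q'$, the local component of $g$ is the twist of $\pi_p$ by an unramified character $\xi_0$. So by (\ref{stable}), the $L$-factor of $g\otimes\psi$ is $1$ and its $\varepsilon$-factor is $\xi_0(p)^{2n}\varepsilon(s,\psi_p)^2$. The product of the numbers $\varepsilon(\half,\psi_p)^2$ over $p\mid q'$ is $\mathcal G(\psi)^2/q'$. At the other primes $\psi$ is unramified, and twisting by it multiplies the product of the $\varepsilon$-factors by $\psi(N_1)$. The factor at infinity does not depend on $\psi$. This gives (\ref{fe}).
\endproof

From now on we assume the hypotheses of the statement in Lemma \ref{lem1}, and implied constants may depend on $\eta$, $k$, $F$ and $\epsilon$. Suppose for a contradiction that $L(\half,g\otimes\chi)=0$. Let $D$ be the order of $\chi$, let $F_0=(D,F)$, and put
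\begin{align*}
J=\{j \bmod D:\ (j,D)=1,\ j\equiv1\bmod F_0\}.
\end{align*}
The Hecke field of $g$ meets $\Q(\mu_D)$ inside $\Q(\mu_{F_0})$. So for each $j\in J$ there is an automorphism of $\mathbb C$ which fixes $g$ and takes $\chi$ to $\chi^j$. Since $k$ is even, the central point is critical, and Shimura's theorem on the Galois equivariance of critical values \cite[Theorem 1]{shi} gives
\begin{align}
\label{vanish} L(\tfrac12,g\otimes\chi^j)=0\qquad\text{for all } j\in J.
\end{align}
All these characters $\chi^j$ are primitive mod $q$. Define
\begin{align*}
W(n)=\frac1{|J|}\sum_{j\in J}\chi^j(n).
\end{align*}

\begin{lemma}[Galois averages]
\label{lem2} For any $d\mid q$ and any integer $y$, we have
\begin{align}
\label{classes} \sum_{\substack{n\bmod q\\ n\equiv y\bmod d}}|W(n)|\ll q^\epsilon\min\Big\{R,\frac qd\Big\}.
\end{align}
For any fixed integer $\nu\ge1$ and any $1\le Z\le q^3$, we have
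\begin{align}
\label{small} \sum_{1\le n\le Z}|W(n)|\ll_\nu q^\epsilon R^{\frac1\nu}\Big(1+\frac{Z^\nu}{q}\Big)^{\frac1\nu}.
\end{align}
\end{lemma}

\proof
For $h\mid D$, let $H_h$ be the kernel of $\chi^h$ in $(\Z/q\Z)^\times$. We detect the condition $(j,D)=1$ by M\"obius inversion. This leaves sums of $\chi^j(n)$ over single residue classes $j\bmod h$, for distinct divisors $h$ of $D$. Such a sum has absolute value $D/h$ if $n\in H_h$, and vanishes otherwise. As $|J|=\phi(D)/\phi(F_0)$, it follows that
\begin{align}
\label{majorant} |W(n)|\ll q^\epsilon\sum_{h\mid D}\frac{1_{H_h}(n)}{h}.
\end{align}

Let $U_d$ be the group of units mod $q$ which are congruent to $1\bmod d$, and let $R'=(2R,q)$. The group $U_{R'}$ is cyclic, and its subgroups of prime order are of the form $U_{q/p}$. Since $\chi$ is primitive, it is nontrivial on each of these, and so it is injective on $U_{R'}$. Hence reduction mod $R'$ is injective on $H_1$. Therefore
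\begin{align}
\label{kernel} |H_h\cap U_d|\le h|H_1\cap U_d|\le 2h\prod_{p\mid q,\ p\nmid d}p\le 2h\min\Big\{R,\frac qd\Big\}.
\end{align}
With (\ref{majorant}), this gives (\ref{classes}).

For (\ref{small}) we use the familiar device of multiplying small elements of a subgroup together; see for example \cite{bks}. Suppose that $A$ of the positive integers up to $Z$ lie in $H_h$. A product of $\nu$ of them lies in $H_h$ and is at most $Z^\nu$, and each integer arises as such a product in $O_\nu(q^\epsilon)$ ways. So by (\ref{kernel}) with $d=1$,
\begin{align*}
A^\nu\ll_\nu q^\epsilon hR\Big(1+\frac{Z^\nu}{q}\Big).
\end{align*}
Inserting this in (\ref{majorant}) gives (\ref{small}).
\endproof

Set
\begin{align*}
\delta=\frac\eta{10},\qquad X=q^\delta,\qquad Y=\frac{q^{2-2\delta}}{R^2},\qquad M=N_1R^2q^{4\delta}.
\end{align*}
By (\ref{hyp}) we have $R\le q^{3/11}$, $Y\ge q$ and $M\le q$. For $(lm,q)=1$, define
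\begin{align*}
K_l(m)=\frac1{|J|}\sum_{j\in J}\frac{\mathcal G(\chi^j)^2}{q}\chi^j(N_1l\overline m).
\end{align*}
Then $|K_l(m)|\le1$. Since $\mathcal G(\chi^j)^2=\sum_{x\bmod q}\chi^j(x)S(1,x;q)$, we also have
\begin{align}
\label{kloos} K_l(m)=\frac1q\sum_{y\bmod q}W(y)\,S(m,y\overline{N_1l};q).
\end{align}

\begin{lemma}[Mollification]
\label{lem3} To contradict (\ref{vanish}) for large $q$, it suffices to prove that
\begin{align}
\label{goal} \sum_{\substack{1\le m\le M\\ (m,q)=1}}|K_l(m)|^2\ll q^{-2\delta}
\end{align}
uniformly for $(l,q)=1$.
\end{lemma}

\noindent{\bf Remark.} By (\ref{classes}), (\ref{kloos}) and Weil's bound, the sum in (\ref{goal}) is $O(N_1R^4q^{-1+4\delta+\epsilon})$. When $q=p^4$, this fails by a small power of $q$.

\proof
Write $L(s,g)^{-1}=\sum_l\mu_g(l)l^{-s}$, so that $|\mu_g(l)|\le\tau(l)$. For $\psi=\chi^j$ with $j\in J$, let
\begin{align*}
A(s,\psi)=\sum_{l\le X}\frac{\mu_g(l)\psi(l)}{l^s},\qquad L(s,g\otimes\psi)A(s,\psi)=\sum_{n\ge1}\frac{\beta(n)\psi(n)}{n^s}.
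\end{align*}
Here $\beta(n)=\sum_{l\mid n,\,l\le X}\mu_g(l)\lambda_g(n/l)$. Thus $\beta(1)=1$, $\beta(n)=0$ for $1<n\le X$, and $\beta(n)\ll n^\epsilon$. Put $\gamma(s)=(2\pi)^{-s}\Gamma(\frac k2+s)/\Gamma(\frac k2)$ and
\begin{align*}
V(y)=\frac1{2\pi i}\int_{(2)}\gamma(s)y^{-s}\frac{ds}s=\frac1{\Gamma(\frac k2)}\int_{2\pi y}^\infty e^{-x}x^{\frac k2-1}\,dx.
\end{align*}
Then $V(y)=1+O(y)$ and $V(y)\ll e^{-y}$. Consider the integral
\begin{align*}
\frac1{2\pi i}\int_{(2)}L(\tfrac12+s,g\otimes\psi)A(\tfrac12+s,\psi)\gamma(s)Y^s\frac{ds}s.
\end{align*}
By (\ref{vanish}), the integrand is entire. We move the line of integration to ${\rm Re}(s)=-2$, apply (\ref{fe}), and average over $j\in J$. This gives
\begin{align}
\label{identity} \sum_{n\ge1}\frac{\beta(n)W(n)}{n^{1/2}}V\Big(\frac nY\Big)=-\omega\sum_{\substack{l\le X,\ m\ge1\\ (lm,q)=1}}\frac{\mu_g(l)\overline{\lambda_g(m)}}{(lm)^{1/2}}K_l(m)V\Big(\frac{mY}{lN_1q^2}\Big).
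\end{align}
By the decay of $V$, the terms with $n>Yq^\delta$ on the left and those with $m>M$ on the right contribute $O(q^{-1})$.

The term $n=1$ equals $1+O(q^{-1})$. We split the terms with $X<n\le Yq^\delta$ into ranges $Z/2<n\le Z$, where $X<Z\le 2Yq^\delta$. By (\ref{small}), such a range contributes at most a constant multiple of
\begin{align}
\label{range} q^\epsilon Z^{-\half}R^{\frac1\nu}\Big(1+\frac{Z^\nu}q\Big)^{\frac1\nu}.
\end{align}
If $Z\le q^{1/2}$, choose $\nu$ with $Z^\nu\le q<Z^{\nu+1}$. Then $2\le\nu\le1/\delta$ and
\begin{align*}
R^{\frac1\nu}\le Z^{\frac{3(\nu+1)}{11\nu}}\le Z^{\frac9{22}},
\end{align*}
so (\ref{range}) is $O(q^{\epsilon-\delta/11})$. If $q^{1/2}<Z\le q^{2/3}$, take $\nu=2$. Then (\ref{range}) is
\begin{align*}
\ll q^\epsilon\Big(\frac{ZR}{q}\Big)^\half\le q^{\epsilon-\frac1{33}}.
\end{align*}
If $Z>q^{2/3}$, take $\nu=1$. Then (\ref{range}) is
\begin{align*}
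\ll q^\epsilon\Big(\frac{R}{Z^{1/2}}+\frac{RZ^{1/2}}q\Big)\ll q^{\epsilon-\frac2{33}}+q^{\epsilon-\frac\delta2}.
\end{align*}
So the left hand side of (\ref{identity}) is $1+o(1)$ as $q\to\infty$.

On the right hand side of (\ref{identity}) we apply the Cauchy--Schwarz inequality to the sum over $m\le M$. If (\ref{goal}) holds, this side is $O(q^\epsilon X^{1/2}q^{-\delta})=O(q^{\epsilon-\delta/2})$. For large $q$ the two sides cannot be equal.
\endproof

\smallskip

It remains to prove (\ref{goal}). We insert (\ref{kloos}), expand the square, and apply Theorem \ref{main2}. Since Kloosterman sums are real and $W$ is supported on the units, the left hand side of (\ref{goal}) is at most a constant multiple of
\begin{align}
\label{expanded} q^{-1+\epsilon}\sum_{y,y'\bmod q}|W(y)W(y')|\Big(\frac{M(y-y',q)}q+M^{\frac23}R^{\frac13}+M^\half\Big(\frac qR\Big)^{\frac14}\Big).
\end{align}
By (\ref{classes}) we have $\sum_y|W(y)|\ll q^\epsilon R$, and for each $y$,
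\begin{align*}
\sum_{y'\bmod q}|W(y')|\,(y-y',q)\le\sum_{d\mid q}d\sum_{\substack{y'\bmod q\\ y'\equiv y\bmod d}}|W(y')|\ll q^{1+\epsilon}.
\end{align*}
Recalling that $M=N_1R^2q^{4\delta}$, we find that (\ref{expanded}) is
\begin{align*}
\ll q^\epsilon\Big(\frac{MR}q+\frac{M^{2/3}R^{7/3}}{q}+\frac{M^{1/2}R^{7/4}}{q^{3/4}}\Big)\ll q^\epsilon\Big(q^{4\delta}\,\frac{N_1R^{11/3}}q+q^{2\delta}\Big(\frac{N_1R^{11/3}}q\Big)^{\frac34}\Big).
\end{align*}
By (\ref{hyp}) and the choice $\eta=10\delta$, this is $O(q^{-5\delta})$. Thus (\ref{goal}) holds, and Theorem \ref{main} follows.

\end{document}
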